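\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dTV}{d_{\mathrm{TV}}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{A Multilevel Algorithm for Learning Mixtures of Product Distributions in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cost of learning a mixture of $k$ product distributions on $\{1,\dots,q\}^n$ from independent samples, without separation or rank assumptions. Even for $q=2$, the best previous bound raises $n$ to a power of order $k^2$. We introduce a multilevel density estimator, in which the estimate on each level generates proposals for the next, and bound its error and cost under three abstract assumptions. Verifying these for product distributions gives total variation error $\eps$ at cost $(nq)^{\mathcal O(\log(k/\eps))}$. For $q=2$ and $\eps\ge k^{-\mathcal O(1)}$, this matches the statistical query lower bound $n^{\Omega(\log k)}$. If the data do not come from a mixture, the Hellinger error is at most $\sqrt2$ times that of the best mixture, plus $\eps$. The result extends to mixtures of products of log-concave densities, such as Gaussians with arbitrary diagonal covariances.
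\end{abstract}

\section{Introduction}

A common way to explain dependence among many observed variables is to postulate a hidden class, within which the variables are independent. With $k$ classes and $n$ variables taking values in $[q]:=\{1,\dots,q\}$, the data then have the distribution
\begin{equation}\label{eq:mixture}
\nu(x)=\sum_{j=1}^k w_j\prod_{i=1}^n p_{j,i}(x_i),\qquad x\in[q]^n .
\end{equation}
The parameters in \eqref{eq:mixture} are in general not identifiable, so the natural goal is to learn the distribution itself. In the framework of Kearns et al.\ \cite{kmrrss}, we receive independent samples and must return a distribution, which we can evaluate or sample from, within total variation distance $\eps$ of the truth. Polynomially many samples contain enough information for this. The difficulty is computational.

Polynomial time algorithms for $k=q=2$ were found in \cite{fm,cgg}. Feldman, O'Donnell and Servedio \cite{fos} treated all $k$, with cost $(n/\eps)^{\mathcal O(k^3)}$ for binary data, up to a factor depending on $k$. Chen and Moitra \cite{cm} lowered the exponent to $\mathcal O(k^2)$. To our knowledge this is still the best bound without further assumptions, whatever form the output takes. Faster algorithms exist when the components are separated \cite{gjmrs}, and when every $p_{j,i}$ is a point mass or uniform on two points. In the latter case the cost is $n^{\mathcal O(\log k)}\eps^{-\mathcal O(1)}$ times a factor exponential in a power of $k$ \cite{cm}.

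The known obstructions are much weaker. Learning decision trees with $k$ leaves reduces to the problem \cite{fos}, and parities give a lower bound of $n^{\Omega(\log k)}$ for statistical query algorithms. The stronger bound $n^{\Omega(\sqrt k)}$ of \cite{cm} applies only when $\eps\le k^{-\Omega(\sqrt k)}$. For constant or inverse polynomial accuracy, it has thus been open whether the exponent of $n$ must grow polynomially in $k$, or only logarithmically.

We close this gap with an idea from the multilevel Markov chain Monte Carlo method of Dodwell, Ketelsen, Scheichl and Teckentrup \cite{dkst}. They sample a high-dimensional posterior through a hierarchy of targets on nested sets of variables. On each level, the variables already present (the coarse modes) are proposed from the distribution on the level below, and the new variables (the fine modes) from a simple independent distribution. The proposal is then corrected against the target of the current level. The coarse level therefore locates the important regions without passing on its bias. In our setting, level $\ell$ consists of the first $\ell$ coordinates, and its target is the corresponding marginal of the data distribution.

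Two changes are needed to turn this into a learning algorithm. First, we cannot evaluate the target, so we replace the Metropolis correction by a likelihood fit to fresh samples. Second, we must propose whole components instead of points. We draw a point from the coarse estimate one coordinate at a time, and propose the \emph{product of the conditional distributions used along the way}. With probability $(\eps/k)^{\mathcal O(1)}$, this product has Hellinger affinity $(\eps/k)^{\mathcal O(1)}$ with any given relevant component. Such a small overlap is enough to place the square root of the component, up to a small error, in a known linear space of dimension $(nq)^{\mathcal O(\log(k/\eps))}$. Fitting sums of squares from these spaces is a convex problem.

The two earlier algorithms closest to ours concern other models. Gatmiry, Kelner and Lee \cite{gkl} learn mixtures of Gaussians with a common spherical covariance in quasi-polynomial time, by passing approximate centres between noise levels and fitting polynomials around them. A quasi-polynomial bound for spherical mixtures was first obtained, by algebraic means, in \cite{dk}. Euclidean accuracy of the centres does not suffice for \eqref{eq:mixture}: Bernoulli products with all means $0$ and all means $n^{-1/2}$ have mean vectors at distance one, but affinity at most $e^{-\sqrt n/2}$. Bakshi et al.\ \cite{bakshi} find the product state closest to a quantum state by extending a cover one qubit at a time and truncating to low weight around its elements. Our local spaces are the classical counterpart of their truncation. Their input consists of copies of the quantum state, whereas we only have samples.

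Our main result, Theorem \ref{thm:main}, states that \eqref{eq:mixture} can be learned with $(nq)^{\mathcal O(\log(k/\eps))}$ samples and operations. There is no further factor depending on $k$, so the cost is quasi-polynomial even when $k$, $q$ and $1/\eps$ are polynomial in $n$. The guarantee covers arbitrary data distributions, with error measured against the best mixture. Unlike the algorithms of \cite{fos,cm}, ours does not return a mixture of $k$ products. It returns a density that can be evaluated and sampled exactly.

Section \ref{sec:single} describes the likelihood fit on a single level. In Section \ref{sec:multi} we build the multilevel algorithm and analyse it under abstract assumptions, which we verify for product distributions in Section \ref{sec:model}. Section \ref{sec:ext} shows that the exponent is sharp for statistical queries and treats continuous data.

\section{Single-level likelihood fitting}\label{sec:single}

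Let $\Omega$ be a finite set, and equip $\R^\Omega$ with the Euclidean inner product and norm. For nonnegative functions $g,h$ on $\Omega$, the \emph{affinity} is
\[
B(g,h):=\langle\sqrt g,\sqrt h\rangle=\sum_{x\in\Omega}\sqrt{g(x)h(x)} .
\]
For probability distributions, the Hellinger distance is given by $H^2:=1-B$, and $H^2\le \dTV\le\sqrt2\,H$. By the Cauchy--Schwarz inequality, passing to marginals cannot decrease $B$. Throughout, \emph{cost} counts data samples, uniform random numbers and arithmetic operations on reals, including comparisons and square roots.

Suppose that we can sample from a distribution $\pi$ on $\Omega$, and that we are given nonzero subspaces $V_1,\dots,V_K$ of $\R^\Omega$ with orthonormal bases $\{\phi_{a,s}\}_s$, $a=1,\dots,K$. The square of a unit vector in $V_a$ is a probability distribution, and we fit $\pi$ by a convex combination of such squares. Write $\phi_a(x)$ for the column vector $(\phi_{a,s}(x))_s$, and set
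\[
D:=\sum_{a=1}^K\dim V_a,\qquad \bar h:=\frac1D\sum_{a,s}\phi_{a,s}^2 .
\]
Every function in every $V_a$ vanishes outside $\Omega^+:=\{\bar h>0\}$, and we use the convention $0/0=0$. Given a tolerance $\kappa\in(0,1]$ and a failure probability $\delta_0\in(0,1)$, let
\[
\theta:=\frac\kappa8,\quad \Gamma:=\frac D\theta,\quad \eta:=\frac{2\theta}{\Gamma^2},\quad
T:=\Big\lfloor\frac{\Gamma^2\log D}{4\theta^2}\Big\rfloor+1,\quad
N:=\Big\lceil2\Gamma^4\log\frac{2TD^2}{\delta_0}\Big\rceil .
\]
Algorithm 1 is a conditional gradient method for the log-likelihood. Its stopping rule is the classical optimality condition for mixture likelihoods \cite{lindsay}. For sums of squares as density models, see \cite{rc}.

\begin{framed}
\noindent{\bf ALGORITHM 1. (Single-level fit)}\\[1ex]
Set $h_0:=\bar h$. For $t=0,\dots,T-1$:
\begin{itemize}
\item From $N$ fresh samples of $\pi$, form the sample averages $\widehat G_a$ for
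\[
G_a:=\EE_{X\sim\pi}\big[\phi_a(X)\phi_a(X)^{\mathsf T}/h_t(X)\big],\qquad a=1,\dots,K.
\]
\item If $(1+7\theta)I-\widehat G_a$ is positive semidefinite for all $a$, stop and return $h_t$.
\item Otherwise, find $a$ and a unit vector $v$ with $v^{\mathsf T}\widehat G_av>1+7\theta$, and set
\[
g_t:=(1-\theta)(v^{\mathsf T}\phi_a)^2+\theta\bar h,\qquad h_{t+1}:=(1-\eta)h_t+\eta g_t .
\]
\end{itemize}
If the loop ends without stopping, return $h_T$.
\end{framed}

Symmetric Gaussian elimination carries out the test and finds $v$ in $\mathcal O(D^3)$ operations. The output is always a convex combination of at most $D+T$ squares of unit vectors from the spaces $V_a$.

\subsection{Convergence analysis of the single-level fit}

\begin{lemma}\label{lem:fit}
The output $h$ of Algorithm 1 is a probability distribution with support $\Omega^+$. With probability at least $1-\delta_0$,
\begin{equation}\label{eq:opt}
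\sum_{x\in\Omega^+}\pi(x)\frac{f(x)^2}{h(x)}\le(1+\kappa)\|f\|^2\qquad\text{for all } f\in V_1\cup\dots\cup V_K .
\end{equation}
\end{lemma}

\begin{proof}
Every unit vector $f\in V_a$ satisfies $f^2\le\sum_s\phi_{a,s}^2\le D\bar h$. Hence all $g_t$ and $h_t$ are probability distributions lying between $\theta\bar h$ and $D\bar h$, which proves the first claim.

It also follows that the entries of $\phi_a\phi_a^{\mathsf T}/h_t$ lie in $[-\Gamma,\Gamma]$. Conditionally on $h_t$, Hoeffding's inequality shows that a given entry of $\widehat G_a-G_a$ exceeds $1/\Gamma$ in modulus with probability at most $2\exp(-N/(2\Gamma^4))$. There are at most $TD^2$ entries in the whole run. So, with probability at least $1-\delta_0$, all the matrices $\widehat G_a-G_a$ have spectral norm at most $D/\Gamma=\theta$. We work on this event. If the algorithm stops, all eigenvalues of all $G_a$ are at most $1+8\theta$, which is \eqref{eq:opt}.

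To see that it does stop, let $\Psi_t:=\sum_{\Omega^+}\pi\log(h_t/\bar h)$, so that $\Psi_0=0$ and $\Psi_t\le\log D$. If an update is made at step $t$, then $u:=g_t/h_t-1$ takes values in $[-1,\Gamma]$ on $\Omega^+$. Since $\theta\le1/8$,
\[
\sum_{\Omega^+}\pi u\ge(1-\theta)\,v^{\mathsf T}G_av-1\ge(1-\theta)(1+6\theta)-1\ge4\theta .
\]
Using $\log(1+z)\ge z-z^2$ for $z\ge-1/2$, we obtain
\[
\Psi_{t+1}-\Psi_t=\sum_{\Omega^+}\pi\log(1+\eta u)\ge4\eta\theta-\eta^2\Gamma^2=\frac{4\theta^2}{\Gamma^2}.
\]
After $T$ updates we would have $\Psi_T>\log D$, which is impossible.
\end{proof}

Maximum likelihood over a convex class is known to be robust in Hellinger distance \cite{bb}. We need a version of this fact that remains informative when the affinities are close to zero.

\begin{lemma}\label{lem:holder}
Suppose the output $h$ satisfies \eqref{eq:opt}. Let $g=\sum_jw_jf_j^2$, with $w_j\ge0$ and $f_j\in V_1\cup\dots\cup V_K$, and assume $\sum_xg(x)\le1$. Then
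\[
\min\{B(\pi,h),\,B(g,h)\}\ \ge\ \frac{B(\pi,g)^2}{\sqrt{1+\kappa}} .
\]
\end{lemma}

\begin{proof}
The function $g$ vanishes outside $\Omega^+$, and \eqref{eq:opt} gives $\sum_{\Omega^+}\pi g/h\le1+\kappa$. On $\Omega^+$ we have
\[
\sqrt{\pi g}=\Big(\frac{\pi g}{h}\Big)^{1/4}\big(\sqrt{\pi h}\big)^{1/2}g^{1/4}
=\Big(\frac{\pi g}{h}\Big)^{1/4}\big(\sqrt{gh}\big)^{1/2}\pi^{1/4}.
\]
H\"older's inequality with exponents $4,2,4$ therefore bounds $B(\pi,g)$ both by $(1+\kappa)^{1/4}B(\pi,h)^{1/2}$ and by $(1+\kappa)^{1/4}B(g,h)^{1/2}$.
\end{proof}

The cost of Algorithm 1 is polynomial in $D$. On $[q]^n$, the obvious choice $V_1=\R^\Omega$ has $D=q^n$, and to do better we need to know roughly where the components lie. A hierarchy of levels will supply this information.

\section{Multilevel learning algorithm}\label{sec:multi}

Let $\mu$ be an arbitrary distribution on $[q]^n$, $q\ge2$, from which we receive samples. For $\ell=0,\dots,n$, let $\Omega_\ell:=[q]^\ell$, where $\Omega_0$ is a single point. The target on level $\ell$ is the marginal $\mu^\ell$ of the first $\ell$ coordinates, which we sample by truncating the data.

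Let $\mathcal P$ be a family of distributions on $[q]^n$, the admissible components. We write $P^\ell$ for the marginal of $P\in\mathcal P$ on $\Omega_\ell$, and $\mathcal P^\ell:=\{P^\ell:P\in\mathcal P\}$. Given $k\ge1$ and $\eps,\delta\in(0,1/2]$, we fix
\begin{equation}\label{eq:param}
\beta:=\frac{\eps^2}{8\sqrt k},\qquad \gamma:=\frac{\beta^2}8=\frac{\eps^4}{512k},\qquad
K:=\Big\lceil\gamma^{-2}\log\frac{2nk}\delta\Big\rceil .
\end{equation}

\subsection{The step from level $\ell-1$ to level $\ell$}

The algorithm has two problem-dependent ingredients. The first is a \emph{proposal distribution} $\Pi(\cdot\mid h)$ on $\mathcal P^{\ell-1}$, defined for each distribution $h$ on $\Omega_{\ell-1}$. A draw from it is a guess at the coarse modes of one component. The second assigns to each $R\in\mathcal P^{\ell-1}$ a \emph{local space} $V(R)\subset\R^{\Omega_\ell}$, which adds the fine mode and leaves room to correct the guess. Algorithm 2 combines the two.

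\begin{framed}
\noindent{\bf ALGORITHM 2. (Multilevel fit)}\\[1ex]
Let $h^0$ be the unique distribution on $\Omega_0$. For $\ell=1,\dots,n$:
\begin{itemize}
\item {\bf Proposal.} Draw $R_1,\dots,R_K$ independently from $\Pi(\cdot\mid h^{\ell-1})$.
\item {\bf Correction.} Run Algorithm 1 with target $\pi=\mu^\ell$, spaces $V(R_1),\dots,V(R_K)$, $\kappa=\eps^2$ and $\delta_0=\delta/(2n)$. Call the result $h^\ell$.
\end{itemize}
Return $\widehat\mu:=h^n$.
\end{framed}

The coarse estimate $h^{\ell-1}$ affects level $\ell$ only through the choice of spaces, and is then discarded. In particular, the number of spaces does not grow with $\ell$.

\subsection{Convergence analysis of the multilevel estimator}

The following theorem reduces the analysis to three conditions. They concern the local spaces, the proposals and the cost, respectively.

\begin{theorem}\label{thm:abstract}
Suppose that, with $\gamma$ as in \eqref{eq:param} and some $\mathcal C\ge1$, the following hold for all $\ell=1,\dots,n$, $P\in\mathcal P$ and $R\in\mathcal P^{\ell-1}$, and all distributions $h$ on $\Omega_{\ell-1}$.
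\begin{itemize}
\item[{\bf M1.}] If $B(P^{\ell-1},R)\ge\gamma$, then $\dist\big(\sqrt{P^\ell},V(R)\big)\le\gamma$.
\item[{\bf M2.}] If $B(P^{\ell-1},h)\ge2\gamma$ and $R'\sim\Pi(\cdot\mid h)$, then $\PP[B(P^{\ell-1},R')\ge\gamma]\ge\gamma^2$.
\item[{\bf M3.}] We have $1\le\dim V(R)\le\mathcal C$, and an orthonormal basis of $V(R)$ can be constructed, and evaluated at a point, at cost $\mathcal C$. If $h$ is given as a convex combination of $J$ squares of unit vectors from local spaces, a draw from $\Pi(\cdot\mid h)$ costs at most $J\mathcal C$.
\end{itemize}
Then the cost of Algorithm 2 is bounded by a fixed polynomial in $n$, $k$, $1/\eps$, $\log(1/\delta)$ and $\mathcal C$. For each mixture $\nu$ of $k$ members of $\mathcal P$, with probability at least $1-\delta$,
\begin{equation}\label{eq:oracle}
B(\mu,\widehat\mu)\ge B(\mu,\nu)^2-\eps^2,\qquad\text{and hence}\qquad H(\mu,\widehat\mu)^2\le2H(\mu,\nu)^2+\eps^2 .
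\end{equation}
\end{theorem}

\begin{proof}
On each level $D\le K\mathcal C$, so the cost bound follows from M3 and the definitions of $T$, $N$ and $K$.

Write $\nu=\sum_{j=1}^kw_jP_j$ and let $\mathcal J:=\{j:B(\mu,P_j)\ge\beta\}$. We first show that, with probability at least $1-\delta$,
\begin{equation}\label{eq:inv}
B(P_j^\ell,h^\ell)\ge2\gamma\qquad\text{for all }j\in\mathcal J
\end{equation}
on every level $\ell$. On level $0$ the affinity equals one.

Condition on the run up to level $\ell-1$, and suppose \eqref{eq:inv} holds there. Call level $\ell$ \emph{successful} if $h^\ell$ satisfies \eqref{eq:opt} and, for every $j\in\mathcal J$, some proposal $R_a$ has $B(P_j^{\ell-1},R_a)\ge\gamma$. By M2 and Lemma \ref{lem:fit}, the conditional probability of failure is at most
\[
k(1-\gamma^2)^K+\frac\delta{2n}\le\frac\delta n .
\]
On a successful level, let $f_j$ be the orthogonal projection of $(P_j^\ell)^{1/2}$ onto the corresponding space $V(R_a)$. By M1,
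\begin{equation}\label{eq:proj}
\|f_j\|\le1,\qquad \big\||f_j|-(P_j^\ell)^{1/2}\big\|\le\big\|f_j-(P_j^\ell)^{1/2}\big\|\le\gamma .
\end{equation}
Since $B(\mu^\ell,P_j^\ell)\ge B(\mu,P_j)\ge\beta$, it follows that $B(\mu^\ell,f_j^2)\ge\beta-\gamma\ge7\beta/8$. Lemma \ref{lem:holder}, with $g=f_j^2$, now gives
\[
B(f_j^2,h^\ell)\ge\frac{(7\beta/8)^2}{\sqrt2}\ge\frac{\beta^2}2=4\gamma .
\]
A second use of \eqref{eq:proj} yields $B(P_j^\ell,h^\ell)\ge3\gamma$, so \eqref{eq:inv} holds on level $\ell$. By induction, all $n$ levels are successful with probability at least $1-\delta$.

On this event, take the functions $f_j$ from level $n$ and put
\[
\nu':=\sum_{j\in\mathcal J}w_jP_j,\qquad g:=\sum_{j\in\mathcal J}w_jf_j^2 .
\]
Subadditivity of the square root and $\sum_j\sqrt{w_j}\le\sqrt k$ give
\[
B(\mu,\nu)\le B(\mu,\nu')+\sum_{j\notin\mathcal J}\sqrt{w_j}\,B(\mu,P_j)\le B(\mu,\nu')+\sqrt k\,\beta .
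\]
The triangle inequality in $\R^{\mathcal J}$, applied at each point $x$, gives
\[
\big\|\sqrt{\nu'}-\sqrt g\big\|^2\le\sum_{j\in\mathcal J}w_j\big\|\sqrt{P_j}-f_j\big\|^2\le\gamma^2 .
\]
Therefore $B(\mu,\nu)-B(\mu,g)\le\sqrt k\beta+\gamma\le\eps^2/4$. Both affinities lie in $[0,1]$, so $B(\mu,g)^2\ge B(\mu,\nu)^2-\eps^2/2$. By Lemma \ref{lem:holder} once more,
\[
B(\mu,\widehat\mu)\ge(1-\eps^2/2)\,B(\mu,g)^2\ge B(\mu,\nu)^2-\eps^2 .
\]
The second inequality in \eqref{eq:oracle} follows from $1-B^2\le2(1-B)$.
\end{proof}

Lemma \ref{lem:holder} squares an affinity, and a loss of this kind could not be compounded over $n$ levels. It is not compounded here, because the affinity being squared is always the one with the true target $\mu^\ell$. This is the benefit of using the coarse level only for proposals.

\section{Mixtures of product distributions}\label{sec:model}

From now on, $\mathcal P$ is the family of all product distributions on $[q]^n$. Their marginals may have zero or arbitrarily small entries. For products $P=\bigotimes_ip_i$ and $R=\bigotimes_ir_i$, the affinity factorises as $B(P,R)=\prod_iB(p_i,r_i)$.

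\subsection{Local spaces and proposals}

Let $R=r_1\otimes\dots\otimes r_{\ell-1}$, and let $r_\ell$ be the uniform distribution on $[q]$. For each $i\le\ell$, extend $e_{i,0}:=\sqrt{r_i}$ to an orthonormal basis $e_{i,0},\dots,e_{i,q-1}$ of $\R^q$. The functions
\[
\phi_s(x):=\prod_{i=1}^\ell e_{i,s_i}(x_i),\qquad s\in\{0,\dots,q-1\}^\ell,
\]
form an orthonormal basis of $\R^{\Omega_\ell}$. Writing $|s|$ for the number of nonzero entries of $s$, we define
\begin{equation}\label{eq:space}
V(R):=\operatorname{span}\{\phi_s:|s|\le d\},\qquad d:=\lceil4\log_2(1/\gamma)\rceil=\mathcal O(\log(k/\eps)).
\end{equation}

For a distribution $h$ on $\Omega_m$, let $h_i(\cdot\mid x_{<i})$ be the conditional distribution of coordinate $i$ given the earlier ones. We take it to be uniform if the prefix $x_{<i}$ has probability zero. Each $x\in\Omega_m$ determines a product distribution
\begin{equation}\label{eq:proposal}
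R^x:=\bigotimes_{i=1}^m h_i(\cdot\mid x_{<i}),
\end{equation}
and we define $\Pi(\cdot\mid h)$ as the law of $R^X$ for $X\sim h$.

\subsection{Convergence analysis}

We verify M1, M2 and M3 in turn.

\begin{lemma}\label{lem:m1}
The spaces \eqref{eq:space} satisfy M1.
\end{lemma}

\begin{proof}
Let $P^\ell=p_1\otimes\dots\otimes p_\ell$ and $b_i:=B(p_i,r_i)$, and suppose $\prod_{i<\ell}b_i\ge\gamma$. The numbers
\[
\big\langle\sqrt{P^\ell},\phi_s\big\rangle^2=\prod_{i=1}^\ell\langle\sqrt{p_i},e_{i,s_i}\rangle^2
\]
are the probabilities of a random vector $S$ with independent entries, and $\PP[S_i=0]=b_i^2$. Since $2-z\le1/z$ for $z>0$,
\[
\EE\big[2^{|S|}\big]=\prod_{i=1}^\ell(2-b_i^2)\le2\prod_{i<\ell}b_i^{-2}\le2\gamma^{-2}.
\]
Parseval's identity and Markov's inequality now give
\[
\dist\big(\sqrt{P^\ell},V(R)\big)^2=\PP\big[|S|\ge d+1\big]\le2^{-d}\gamma^{-2}\le\gamma^2 . \qedhere
\]
\end{proof}

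The next proof uses the multiplicative decomposition of Hellinger integrals along a filtration (cf.\ \cite[Chapter IV]{js}), which is elementary in our setting. It needs no assumption on $h$. This matters because the coarse estimate is not given as a mixture of products.

\begin{lemma}\label{lem:m2}
The proposals \eqref{eq:proposal} satisfy M2.
\end{lemma}

\begin{proof}
Let $m=\ell-1$ and, to shorten the notation, write $P=p_1\otimes\dots\otimes p_m$ for $P^{\ell-1}$. Set $b_i(x_{<i}):=B\big(p_i,h_i(\cdot\mid x_{<i})\big)$, so that $B(P,R^x)=\prod_ib_i(x_{<i})$. Define a probability distribution $\lambda$ on $\Omega_m$ by the conditionals
\[
\lambda_i(a\mid x_{<i}):=\frac{\sqrt{p_i(a)\,h_i(a\mid x_{<i})}}{b_i(x_{<i})},\qquad a\in[q],
\]
taking the uniform distribution when the denominator is zero. Multiplying over $i$, we find
\begin{equation}\label{eq:chain}
\sqrt{P(x)h(x)}=B(P,R^x)\,\lambda(x)\qquad\text{for all }x\in\Omega_m ,
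\end{equation}
where both sides vanish if some $b_i(x_{<i})=0$.

Let $A:=\{x:B(P,R^x)\ge\gamma\}$. By \eqref{eq:chain}, the points outside $A$ contribute at most $\gamma$ to $B(P,h)$. If $B(P,h)\ge2\gamma$, the Cauchy--Schwarz inequality therefore gives
\[
\gamma\le\sum_{x\in A}\sqrt{P(x)h(x)}\le\sqrt{h(A)} .
\]
Thus $h(A)\ge\gamma^2$, as required.
\end{proof}

\begin{lemma}\label{lem:m3}
Assumption M3 holds with $\mathcal C=(nq)^{\mathcal O(d)}$. Moreover, on any level $\ell\le n$, a convex combination of $J$ squares of unit vectors from local spaces can be evaluated and sampled exactly at cost $J\mathcal C$.
\end{lemma}

\begin{proof}
We have $1\le\dim V(R)=\sum_{j\le d}\binom\ell j(q-1)^j\le(nq)^d$. The vectors $e_{i,c}$ are found by the Gram--Schmidt process in $\mathcal O(nq^3)$ operations, and each $\phi_s(x)$ takes $\mathcal O(n)$ more. For $f=\sum_{|s|\le d}c_s\phi_s$, orthonormality in the coordinates after $i$ gives
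\[
\sum_{x_{i+1},\dots,x_\ell}f(x)^2=\sum_{\substack{|s|,|s'|\le d\\ s_{>i}=s'_{>i}}}c_sc_{s'}\prod_{t\le i}e_{t,s_t}(x_t)\,e_{t,s'_t}(x_t).
\]
So the probability of any prefix under a combination of $J$ squares costs $\mathcal O(Jn(nq)^{2d})$. With at most $nq$ such evaluations we can draw $X$ one coordinate at a time. The conditional distributions computed on the way are the factors of $R^X$.
\end{proof}

Combining the three lemmas with Theorem \ref{thm:abstract} gives our main result.

\begin{theorem}\label{thm:main}
Let $n,k\ge1$, $q\ge2$ and $\eps,\delta\in(0,1/2]$, and let $\mu$ be any distribution on $[q]^n$. Algorithm 2, with \eqref{eq:space} and \eqref{eq:proposal}, has cost at most
\begin{equation}\label{eq:cost}
(nq)^{C\log(k/\eps)}\,\big(\log(2/\delta)\big)^{C},
\end{equation}
where $C$ is an absolute constant. With probability at least $1-\delta$, its output satisfies
\[
H(\mu,\widehat\mu)^2\le2\min_\nu H(\mu,\nu)^2+\eps^2,
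\]
where $\nu$ ranges over all mixtures of $k$ product distributions. In particular, if $\mu$ is such a mixture, then $\dTV(\mu,\widehat\mu)\le\sqrt2\,\eps$. The distribution $\widehat\mu$ can be evaluated and sampled exactly within the cost \eqref{eq:cost}.
\end{theorem}

\begin{proof}
The minimum is attained by compactness. Apply Theorem \ref{thm:abstract} to a minimiser, using Lemmas \ref{lem:m1}--\ref{lem:m3}. Since $nq\ge2$ and $d=\mathcal O(\log(k/\eps))$, any fixed polynomial in $n$, $k$, $1/\eps$ and $(nq)^d$ is at most $(nq)^{\mathcal O(\log(k/\eps))}$. The last assertion follows from Lemma \ref{lem:m3} with $J\le D+T$.
\end{proof}

The exponent of $n$ in \eqref{eq:cost} is of smaller order than the exponent $k^2$ of \cite{cm} whenever $\log(1/\eps)=o(k^2)$. For fixed $k$ and $\eps=n^{-\Theta(1)}$, on the other hand, the algorithms of \cite{fos,cm} are polynomial and our bound is not.

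\section{Sharpness and continuous data}\label{sec:ext}

\subsection{Comparison with the statistical query lower bound}

A statistical query of tolerance $\tau$ returns $\EE_\mu[\psi]$ up to an error $\tau$, for a chosen function $\psi$ with values in $[-1,1]$ \cite{kearns}. Algorithm 2 fits this model. It uses the data only to estimate the entries of the matrices $G_a$, and by the proof of Lemma \ref{lem:fit}, tolerance $\Gamma^{-2}$ is sufficient after rescaling. We measure an algorithm that makes $m$ queries of tolerance $\tau$ by $m\tau^{-2}$. The lower bound below is the standard parity argument (cf.\ \cite{kearns,cm}), included for completeness.

\begin{corollary}
Let $q=2$, let $n$ be sufficiently large and let $2\le k\le2^{\sqrt n}$. Fix $c>0$ and suppose $k^{-c}/8\le\eps<1/4$. The least value of $m\tau^{-2}$ for which mixtures of $k$ product distributions can be learned to total variation error $\eps$, with probability at least $1/2$, is $n^{\Theta(\log k)}$.
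\end{corollary}

\begin{proof}
The upper bound follows from Theorem \ref{thm:main} and the observation above. For the lower bound, identify the alphabet with $\{\pm1\}$ and put $r:=\lfloor\log_2k\rfloor+1$. For $S\subset[n]$ with $|S|=r$, let $\mu_S$ be uniform on $\{x:\prod_{i\in S}x_i=1\}$. This is a mixture of $2^{r-1}\le k$ products, and distinct $\mu_S$ are at total variation distance $1/2$.

If $U$ denotes the uniform distribution, then $\EE_{\mu_S}[\psi]-\EE_U[\psi]$ is the Fourier coefficient of $\psi$ at $S$. By Parseval's identity, $\EE_U[\psi]$ is a valid answer for all but at most $\tau^{-2}$ sets $S$. Let the oracle give this answer whenever it is valid. For fixed internal randomness, the algorithm then has the same output for all but at most $m\tau^{-2}$ sets, and that output is accurate for at most one of them. Averaging over $S$ gives $m\tau^{-2}+1\ge\frac12\binom nr\ge\frac12(n/r)^r=n^{\Omega(\log k)}$.
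\end{proof}

\subsection{Products of log-concave densities}

Mixtures of axis-aligned Gaussians were learned without separation in \cite{fos06}, in time polynomial in $n$ for fixed $k$, given bounds on the means and variances. We obtain a quasi-polynomial bound for a larger class, with no dependence on such parameters. The reduction flattens each marginal on intervals of small mass, as was done for univariate mixtures in \cite{cdss}.

\begin{corollary}
Let $\mu$ be a mixture of $k$ distributions on $\R^n$, each a product of univariate log-concave densities, and let $\eps\in(0,1/2]$. At cost $(nk/\eps)^{\mathcal O(\log(k/\eps))}$ we can compute a density that, with probability at least $9/10$, is within total variation distance $\eps$ of $\mu$.
\end{corollary}

\begin{proof}
Let $t:=\eps/(16n)$ and $\zeta:=\eps t^2/(4k)$. Draw $M$ samples. Almost surely, their $i$th coordinates cut the $i$th axis into $q:=M+1$ intervals. The masses of these intervals under the $i$th marginal of $\mu$ are uniform spacings, so each exceeds $\zeta$ with probability $(1-\zeta)^M$. Choose $M=(nk/\eps)^{\mathcal O(1)}$ with $nq(1-\zeta)^M\le1/20$, and assume from now on that no mass exceeds $\zeta$. Each interval then has mass at most $t^2$ under the corresponding marginal of every component of weight at least $\eps/(4k)$.

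Let $F$ replace each coordinate by the index of its interval. Let $L$ replace each index, independently, by a uniform point of that interval, or of a fixed bounded subinterval if the interval is unbounded. Then $F\mu$ is a mixture of $k$ products on $[q]^n$. Theorem \ref{thm:main} gives, at the stated cost and with probability at least $19/20$, an estimate $\widehat\mu$ with $\dTV(F\mu,\widehat\mu)\le\eps/2$. We return $L\widehat\mu$. Since $L$ cannot increase total variation distance, it remains to show that $\dTV(\mu,LF\mu)\le\eps/2$.

Consider a marginal $p$ of a component of weight at least $\eps/(4k)$. Take its upper semicontinuous version, and translate so that its maximum $p_*$ is attained at $0$. The set $A:=\{p\ge tp_*\}$ is a bounded interval, and we claim that its complement has mass at most $t$. If there is any mass beyond the right endpoint $b$ of $A$, then $b>0$ and $p(b)=tp_*$. By log-concavity, $p(x)\ge p_*t^{x/b}$ on $[0,b]$, and the reverse inequality holds on $[b,\infty)$. Hence $\int_b^\infty p\le\frac t{1-t}\int_0^bp$, that is, $\int_b^\infty p\le t\int_0^\infty p$. The same argument on the left proves the claim.

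Let $\bar p$ be the flattened version of $p$. Intervals contained in $A$ have length at most $t^2/(tp_*)=t/p_*$. As $p$ is unimodal, its oscillations on these intervals sum to at most $2p_*$, so they contribute at most $2t$ to $\int|p-\bar p|$. At most two other intervals meet $A$. The remaining intervals thus have total mass at most $t+2t^2\le3t$, and contribute at most $6t$. This gives $\dTV(p,\bar p)\le4t$. Summing over the coordinates and adding the total weight of the lighter components, we obtain $\dTV(\mu,LF\mu)\le4nt+\eps/4=\eps/2$.
\end{proof}

\section{Conclusion}

We have shown that arbitrary mixtures of $k$ product distributions can be learned at cost $(nq)^{\mathcal O(\log(k/\eps))}$. For binary data and $\eps\ge k^{-\mathcal O(1)}$, the exponent of $n$ drops from order $k^2$ to order $\log k$, which is optimal for statistical query algorithms. The method carries the coarse-level proposals of \cite{dkst} from sampling to learning. Each level needs only a weak overlap with the components from the level below, and the correction against fresh data restores that overlap for the level above.

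Theorem \ref{thm:abstract} does not use the product structure, and applies to any family of components with suitable local spaces and proposals. Two questions remain open for product mixtures. Our algorithm uses quasi-polynomially many samples, and we do not know whether polynomially many suffice at the same running time. We also do not know whether the output can be made a mixture of $k$ products at this cost.

\end{document}
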